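# Grassmann, Segre and Chow varieties are almost never secant defective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be an invariant variety of dimension n in the projectivization of an irreducible representation of dimension N. If 2N ≥ (3n+4)³ and a condition on 3-jets holds, then every secant variety of X has the expected dimension. With an extra argument for three-way tensors, this proves the Baur–Draisma–de Graaf conjecture for all but finitely many Grassmannians. It also proves the Abo–Ottaviani–Peterson conjecture for all but finitely many formats of bounded aspect ratio, and the Arrondo–Bernardi conjecture for all but finitely many Chow varieties.

## 1. Introduction

We work over ℂ. Let X ⊂ ℙ(E) be irreducible, with dim X = n and dim E = N. We call X *nondefective* if its secant varieties satisfy

$$\dim\sigma_r(X)=\min\{r(n+1),N\}-1\qquad\text{for every } r.$$

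The generic X-rank is then exactly ⌈N/(n+1)⌉. Alexander and Hirschowitz [AH] classified the defective Veronese varieties. Three analogous classifications are conjectured.

- **Grassmannians** [BDG]. For 3 ≤ k ≤ m/2, only Gr(3,7), Gr(4,8) and Gr(3,9) are defective.
- **Segre varieties** [AOP1]. With at least three factors, the only defective formats are the unbalanced ones, 3×a×a with a odd, 3×4×4, and 2×2×a×a.
- **Chow varieties** [AB]. The variety of products of d ≥ 3 linear forms is never defective.

### Previous results

The best general result is due to Taveira Blomenhofer and Casarotti [BC]. If X is invariant under a group acting irreducibly on E, then σ_r(X) has the expected dimension whenever |r − N/(n+1)| ≥ n+1. This leaves about 2n values of r undecided for each X, including those that determine the generic rank.

Results for all r are known in special families:

- formats a×a×a [Li], certain other three-way formats [St], and 2×⋯×2 [CGG], with further arithmetically favourable formats in [AOP1];
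- Segre–Veronese varieties with all degrees at least 3 [GO, ABGO], and many with all degrees at least 2 [Ba];
- Chow varieties of cubics, or of forms in at most four variables [Ab, TV].

For Grassmannians there are also computer checks for small m [BDG], the cases r ≤ 12 [Bo], and asymptotically sharp bounds for k = 3 [AOP2]. To my knowledge, there was no k ≥ 3 for which the conjecture was known for all large m.

### New results

Assume n ≥ 2. Let x be a smooth point and P ⊂ T_xX a two-dimensional subspace. Choose local coordinates y₁, y₂, z₁, …, z_{n−2} centred at x with P = {dz = 0}, and a local lift φ(y,z) ∈ E of the embedding. Let **B = B(x,P)** be the span of the Taylor coefficients of φ at the 3n+4 monomials

$$y^\alpha\quad(|\alpha|\le3),\qquad z_ky^\beta\quad(|\beta|\le1).$$

Let **A = A(x,P)** be the span obtained by omitting the four cubic monomials. These spaces are intrinsic. They are the spans of the schemes defined by I² and I² + 𝔪³ respectively, where 𝔪 is the maximal ideal and I = (z) + 𝔪².

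**Condition (J).** For some, hence for general, (x,P) we have dim B = 3n+4.

**Theorem A.** *Suppose that X is invariant under a group acting linearly and irreducibly on E, that (J) holds, and that*

$$2N\ge(3n+4)^3.\tag{1}$$

*Then X is nondefective.*

Condition (J) cannot be dropped, since ℙ¹×ℙ¹ embedded by O(2a,2) is defective for every a.

**Theorem B.**

1. *Only finitely many Grassmannians Gr(k,m) with 3 ≤ k ≤ m/2 are defective. None with k ≥ 16 is defective.*
2. *Consider Segre varieties of format a₁×⋯×a_d, with d ≥ 3 and all a_i ≥ 2. Those satisfying (1) are nondefective. For each η, only finitely many formats with max a_i ≤ η min a_i are defective, counting all d together. No format a×⋯×a with d ≥ 11 is defective.*
3. *A Segre–Veronese variety satisfying (1) is nondefective, except possibly when one factor is ℙ¹ and the degrees of the other factors sum to at most 2.*
4. *Only finitely many Chow varieties with d ≥ 3 are defective.*

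The conjectures are not proved in full. I do not eliminate the finite sets of remaining cases, and Segre formats with very unequal factors that violate (1) are not covered.

### Method and credits

The idea of excluding defect by a condition on jets comes from Dickenstein, Di Rocco and Piene; compare [DDP, Prop. 2.5(c)]. If an embedding spans one more order of jets, then the leading form of an osculating hyperplane section is general, and this rules out higher dual defect. Our argument for secant defect has a similar step.

When three double points collide in a plane, the limiting hyperplanes osculate along that plane, with a prescribed binary cubic as leading form. Under (J) this cubic can be chosen freely. Colliding almost all the points in triples gives enough freedom to absorb the error term in [BC].

Collisions go back to Évain. Galuppi and Oneto [GO] describe the planar limit, and their criterion traps a single collision of n+1 points between two simpler schemes. Section 2 adapts the stationarity argument of [Åd, Ne, BC]. The exchange step in Proposition 4 is the one behind Rado's transversal theorem. The specializations in Section 5 follow [AOP1, BO].

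## 2. Stationarity

Let V be a finite-dimensional vector space. Let F_t ⊂ V* be an algebraic family of M-dimensional subspaces, parametrized by an irreducible variety. We call the F_t *conditions*. The *rank* of a subspace W ⊂ V is the dimension of its image in F_t* for general t.

For general t₁, t₂, … put

$$R_i=(F_{t_1}+\dots+F_{t_i})^\perp,\qquad \rho_i=\dim R_i,\qquad \varepsilon_i=\rho_{i-1}-\rho_i .$$

The *drop* ε_{i+1} is the rank of R_i, so M = ε₁ ≥ ε₂ ≥ ⋯. Let W_i be the sum of the spaces R_i over all tuples for which R_i has its generic dimension.

**Lemma 1.** *If ε_{i+1} = ε_{i+2} = ε, then W_i has rank ε and dim W_i ≥ iε.*

*Proof.* Fix a general t and let π: V → F_t* be restriction. By hypothesis π(R_{i+1}) = π(R_i). By symmetry, π(R_i) is unchanged when one of t₁, …, t_i is replaced by a general parameter. Replacing them one at a time shows that π(R_i) does not depend on the general tuple. By continuity it equals π(W_i), so W_i has rank ε.

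Now impose the conditions on W_i instead of V. Since R_i ⊂ W_i, the (i+1)st drop is still ε. Hence each of the first i drops is at least ε. ∎

**Lemma 2.** *Suppose a group acts on V and compatibly on the family, and every proper invariant subspace of V has dimension at most D. Then:*

(a) *if ρ_i > D and ε_{i+1} < M, then ε_{i+2} < ε_{i+1};*

(b) *either $\rho_j=\dim V-jM$ or $\rho_j\le D+\binom M2$;*

(c) $\rho_j\le\max\{D,\ \dim V-jM+\binom M2\}$.

*Proof.* If ρ_i > D, the invariant subspace W_i equals V and has rank M. So (a) follows from Lemma 1.

If ρ_j ≠ dim V − jM, then ε_j < M. By (a), the following drops are distinct positive integers below M until the dimension is at most D. This proves (b).

If ρ_j > D, then by (a) the nonzero numbers M − ε_i with i ≤ j are distinct and less than M. This proves (c). ∎

## 3. Proof of Theorem A

Assume (J), so that dim A = 3n and dim B/A = 4.

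**Lemma 3.** *Let C be a general hyperplane of B containing A. There are three points of X, depending on a parameter t, such that every vector of C is a limit as t → 0 of vectors in the sum of their affine tangent spaces.*

*Proof.* Write φ(y,0) = Σ φ_α y^α. There is a binary cubic c with distinct roots such that

$$C=A+\Big\{\sum_{|\alpha|=3}\xi(y^\alpha)\varphi_\alpha\ :\ \xi \text{ a functional on binary cubics with } \xi(c)=0\Big\}.$$

Choose a triangle ℓ₁ℓ₂ℓ₃ = 0 in ℂ² whose equation has leading form c. Let p₁, p₂, p₃ be its vertices, and take the points (y,z) = (tp_i, 0).

A polynomial of degree at most 3 that is singular at the vertices is a multiple of ℓ₁ℓ₂ℓ₃. So any functional ξ on such polynomials that kills ℓ₁ℓ₂ℓ₃ is a combination of values and first derivatives at the p_i. Applying this combination to y ↦ φ(ty,0) gives a vector

$$\sum_{|\alpha|\le3}t^{|\alpha|}\xi(y^\alpha)\varphi_\alpha+O(t^4)$$

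in the sum of the three tangent spaces.

The values of ξ in degrees at most 2 can be prescribed arbitrarily. After rescaling, we obtain every φ_α with |α| ≤ 2 as a limit. Taking ξ to vanish in degrees at most 2 gives the required cubic combinations.

Finally, the p_i are not collinear. So suitable combinations of the vectors ∂φ/∂z_k (tp_i,0) converge to the Taylor coefficients at z_k, z_k y₁ and z_k y₂. ∎

**Proposition 4.** *Let r = 3q+p with 0 ≤ p ≤ 2. Suppose that q+2 general spaces A are linearly independent and that q general spaces B span E. Then σ_r(X) has the expected dimension.*

*Proof.* Let S be the sum of p general affine tangent spaces. Choose q general pairs A_i ⊂ B_i and general hyperplanes A_i ⊂ C_i ⊂ B_i. Put

$$\Sigma=S+C_1+\dots+C_q .$$

By Lemma 3, semicontinuity and Terracini's lemma, dim σ_r(X) + 1 ≥ dim Σ. We are done if Σ = E, so assume Σ ≠ E.

Then some B_i is not contained in Σ. The space of all our choices is irreducible and symmetric in the indices. Hence no B_i is contained in Σ.

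Each A contains the affine tangent space at its point. So dim S = p(n+1), and the sum S + A₁ + ⋯ + A_q is direct. Suppose there is a nontrivial relation s + Σ c_i = 0 with s ∈ S and c_i ∈ C_i. Then c_i ∉ A_i for some i.

Write C_i = C′ ⊕ ℂc_i with A_i ⊂ C′, and choose b ∈ B_i outside Σ. Replace C_i by C′ ⊕ ℂb. The new sum still contains c_i, because of the relation, so it equals Σ ⊕ ℂb. This is impossible, since general hyperplanes maximize dim Σ.

So there is no relation, and dim Σ = p(n+1) + q(3n+3) = r(n+1). ∎

*Proof of Theorem A.* Put ν = N/(n+1). By Terracini's lemma it suffices to treat the *critical values* r = ⌊ν⌋ and r = ⌈ν⌉. For these, ν − 3 < 3q < ν + 1. Inequality (1) gives $\nu>3\binom{3n+5}{2}$. Therefore

$$N-3n(q+2)>\nu-7n>\binom{3n}{2},$$

$$q(3n+4)>N+\frac\nu3-(3n+4)>N+\binom{3n+4}{2}.$$

Apply Lemma 2 with V = E* and D = 0. Part (b) shows that q+2 general spaces A are independent. Part (c) shows that q general spaces B span E. Proposition 4 finishes the proof. ∎

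## 4. Verifying (J)

In the standard affine chart T of a Segre–Veronese variety or a Grassmannian, Taylor coefficients of different degrees lie in different summands of a grading E = ⊕E_j. So (J) is equivalent to the following two conditions.

- **(J2)** The subspace P·T ⊂ S²T injects into E₂.
- **(J3)** S³P injects into E₃. Equivalently, the cubic coordinate functions restrict onto S³P*.

**Lemma 5.** *Let X = ∏ℙ^{n_i} be embedded in degrees d_i, and put δ = Σd_i. Suppose that δ ≥ 3, that δ − d_i ≥ 3 whenever n_i = 1, and that X is not the Segre variety (ℙ¹)⁴. Then (J) holds.*

*Proof.* Write T = ⊕T_i and take P general.

*(J2).* The kernel of S²T → E₂ is the sum of the S²T_i with d_i = 1. Suppose it contains a nonzero ω ∈ P·T. Let U be the smallest subspace with ω ∈ S²U. Then U = ⊕U_i with U_i ⊂ T_i, and U_i = 0 when d_i > 1.

The form ω is nondegenerate on U* and vanishes on the annihilator of U∩P. Hence dim U ≤ 2 dim(U∩P).

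If P ⊂ U, then all d_i = 1 and Σ min(2,n_i) ≤ 4. There are at least three factors, so one of them is ℙ¹. By hypothesis there are then at least four factors. Thus X = (ℙ¹)⁴, which is excluded.

If dim(U∩P) = 1, then P meets a sum of at most two spaces T_i with d_i = 1. As P is general, the remaining factors have total dimension at most 1. This also contradicts the hypotheses.

*(J3).* Form a list containing d_i copies of the image of T_i* in P*. This image is P* if n_i ≥ 2. Otherwise it is a line, and different factors give different lines.

We claim the following for any list of nonzero subspaces of P*. Suppose it has at least e entries, and at least e entries different from any given line. Then products of elements from e distinct positions span S^eP*.

This is clear if e = 0 or if no entry is a line. Otherwise remove an entry ℂℓ. By induction on e, the span of the products contains ℓ·S^{e−1}P*. Moreover, e entries different from ℂℓ give a product not divisible by ℓ. This proves the claim, and the case e = 3 is (J3). ∎

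**Lemma 6.** *Condition (J) holds for Gr(k,m) if 3 ≤ k ≤ m/2 and m ≥ 9.*

*Proof.* Write ℂ^m = ⟨e₁,…,e_k⟩ ⊕ T₁ ⊕ ⋯ ⊕ T_k with all T_i ≠ 0. If k = 3, take dim T_i ≥ 2. Use the chart ⋀_i (e_i + Σ_j w_{ij}), where w_{ij} ∈ T_j.

Setting w_{ij} = 0 for i ≠ j gives a Segre variety covered by Lemma 5. Take a general plane P = ⟨u,v⟩ tangent to it, with components u_i, v_i ∈ T_i. Then (J3) holds.

Suppose uw + vw′ maps to zero in E₂. For distinct h, i, j, consider the component in which the pair e_h, e_i is replaced by an element of T_h ⊗ T_j. It gives

$$u_h\otimes w_{ij}+v_h\otimes w'_{ij}=0 .$$

The plane P injects into ⊕_{h≠i,j} T_h, so w_{ij} = w′_{ij} = 0. Thus w and w′ are tangent to the Segre variety, and (J2) follows from Lemma 5. ∎

**Lemma 7.** *Condition (J) holds for the Chow variety of degree d in m+1 variables if d ≥ 5 and m ≥ 4, or if d = 4 and m ≥ 11.*

*Proof.* At a general point use the chart ∏(ℓ_i + w_i), with w_i in a complement of ℓ_i. Put L_I = ∏_{l∉I} ℓ_l. For P = ⟨u,v⟩, a relation among the generators of B has the form

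$$\vartheta+\sum_{i<j}L_{ij}\,(u_iw_j+u_jw_i+v_iw'_j+v_jw'_i)+\sum_{a=0}^3c_a\Gamma_a=0 .$$

Here ϑ lies in the affine tangent space, hence in the ideal (L₁,…,L_d). The vector Γ_a is the coefficient of s^a in Σ_{|I|=3} L_I ∏_{i∈I}(u_i + sv_i). We must show that all c_a vanish and that (w,w′) is a multiple of (v,−u).

*Case d ≥ 5.* Take u_i = f and v_i = t_i g, with general linear forms f, g and general scalars t_i. Reduce modulo (ℓ₁,ℓ₂,ℓ₃). Only the terms with I = {1,2,3} survive, and f, g remain independent. Hence all c_a = 0.

Reducing modulo (ℓ_i,ℓ_j) now gives

$$f\,(w_i+w_j)+g\,(t_jw'_i+t_iw'_j)\equiv0.\tag{2}$$

So w_i + w_j ≡ a_{ij}ℓ_i + a_{ji}ℓ_j modulo g, for some scalars a_{ij}. Any four of the ℓ_i are independent modulo g. The identity

$$(w_i+w_j)+(w_k+w_l)=(w_i+w_k)+(w_j+w_l)$$

therefore shows that a_{ij} = a_i does not depend on j. The vectors w_i − a_iℓ_i have pairwise sums zero modulo g, so they all vanish modulo g.

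Thus w_i ≡ ξ_i g modulo ℓ_i. The same argument applied to w′_i/t_i gives w′_i ≡ ξ′_i f. Equation (2) becomes ξ_i + ξ_j + t_jξ′_i + t_iξ′_j = 0. The conclusion now follows from (J2) for (ℙ¹)^d.

*Case d = 4.* Take the twelve forms ℓ_i, u_i, v_i independent. As before, all c_a = 0, and the coefficient of L_{ij} vanishes modulo (ℓ_i,ℓ_j).

Linear syzygies of independent linear forms are Koszul. Hence w_i and w′_i lie in ⟨ℓ_i,u_i,v_i,ℓ_j,u_j,v_j⟩ for every j ≠ i, and so in ⟨ℓ_i,u_i,v_i⟩. The conclusion follows from (J2) for (ℙ²)⁴. ∎

## 5. Three-way tensors

Inequality (1) never holds for three-way tensors, so we need a smaller error term than Lemma 2 provides. Fix η and let m → ∞ in one of two cases:

- **(G)** X = Gr(3,H) and E = ⋀³H, with dim H = m. Put H₁ = H₂ = H₃ = H.
- **(S)** X is the Segre variety in E = H₁⊗H₂⊗H₃, with dimensions a, b, c ∈ [m, ηm].

**Theorem 8.** *In both cases X is nondefective for all large m.*

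Condition (J) holds by Lemmas 5 and 6. We write wedge and tensor products by juxtaposition.

A *frame* consists of nine independent vectors e_i, f_i, g_i ∈ H_i, for i = 1,2,3. A general pair (x,P) comes from a frame through the map

$$y\longmapsto\prod_i(e_i+y_1f_i+y_2g_i).$$

Put Q_{ij} = ⟨e_ie_j, f_ie_j + e_if_j, g_ie_j + e_ig_j⟩. Then A = Q₁₂H₃ + Q₁₃H₂ + Q₂₃H₁. The space B is spanned by A and the coefficients of the displayed product.

Let F denote either the family A or the family B, and put M = dim F. Let q₀ = ⌊N/M⌋, and let Δ be the codimension of the sum of q₀ general spaces F.

**Proposition 9.** *Δ = o(m²).*

*Proof of Theorem 8 from Proposition 9.* Let h be the least integer with $\binom{h+1}{2}>\Delta$. Then h = o(m), and in particular h < M. We use Lemma 2(a) with D = 0.

If q₀ − h general spaces F were dependent, we would have M − ε_{q₀−h+i} ≥ i for 1 ≤ i ≤ h. If q₀ + h general spaces F did not span E, we would have ε_{q₀+h+1−i} ≥ i for 1 ≤ i ≤ h. Either case gives $\Delta\ge\binom{h+1}{2}$, a contradiction.

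For a critical value r, we have q = ⌊r/3⌋ = N/(3n+3) + O(1). This is smaller than N/(3n), and larger than N/(3n+4), by at least a positive constant times m. So Proposition 4 applies. ∎

### 5.1 A slice lemma

Fix a vector space K of dimension τ. In this subsection, implied constants may depend on τ and η. For K₀ ⊂ K we use the following data.

| | (G), with H = H′ ⊕ K | (S) |
|---|---|---|
| Λ | ⋀²H′ | H₂ ⊗ H₃ |
| V | (⋀³H′)^⊥ ⊂ E* | (K ⊗ Λ)* |
| V(K₀) | (⋀³(H′+K₀))^⊥ | (K₀ ⊗ Λ)^⊥ |
| large condition | F, for a frame in H | F, for the format K⊗H₂⊗H₃ |
| Q ⊂ Λ | Q₁₂+Q₁₃+Q₂₃, for a frame in H′ | Q₂₃ |
| κ = dim Q | 9 | 3 |
| θ | 1/3 | a/(a+b+c) |

A *small condition* is a space K ⊗ Q. Let λ = dim Λ, and let μ be the dimension of a large condition. Then λ has order m², and θ is bounded away from 0 and 1. For large m we have μ² ≤ γλ, with γ depending only on η.

**Lemma 10.** *There is τ₀, depending only on η, with the following property. Fix τ ≥ τ₀ and suppose that*

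$$j\mu=(1-\theta)\tau\lambda+O(m),\qquad j'\kappa=\theta\lambda+O(m).$$

*Then, for large m, the subspace of V satisfying j general large conditions and j′ general small conditions has dimension at most*

$$\max\{\dim V-j\mu-j'\kappa\tau,\ (\kappa\tau)^2\}.$$

*Proof.* **Step 1: large conditions on a fixed V(K₀).** Let s be the codimension of K₀ in K, so that dim V(K₀) = sλ + O(m). Let ψ(s) be the dimension of the subspace of V(K₀) satisfying j − τ² general large conditions. It depends only on s and is nondecreasing in s.

For s ≥ 9, Lemma 2 applies to V(K₀) with D = O(m) and with conditions of dimension μ − O(1). The dimension is exactly μ when K₀ = 0. We check this in each case.

In case (S), a large condition restricts to the space F of the format (K/K₀)⊗H₂⊗H₃, and the representation is irreducible.

In case (G), put H″ = H′ + K₀. The span U of a general frame meets H″ trivially, and F ⊂ ⋀²U ∧ H. So F meets ⋀³H″ trivially. Under a Levi subgroup of the stabilizer of H″, the space V(K₀) is the sum of the distinct irreducibles

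$$\textstyle\bigwedge^i(H/H'')^*\otimes\bigwedge^{3-i}H''^*,\qquad i=1,2,3.$$

The first generates V(K₀) under the stabilizer, and the other two have dimension O(m).

Parts (b) and (c) of Lemma 2 now give, for s ≥ 9,

$$\psi(s)\le\max\{s-(1-\theta)\tau,\ \gamma\}\,\lambda+O(m),$$

$$\psi(s)\le\max\{0,\ s-(1-\theta)\tau+\gamma\}\,\lambda+O(m).$$

Put s₀ = ⌊(1−θ)τ − γ⌋. Choose τ₀ so large that s₀ ≥ 9 and θs₀ ≥ γ+1. Since s − (1−θ)τ = θs − (1−θ)(τ−s), we obtain

$$\psi(s)=O(m)\ \text{ for } s\le s_0,\qquad \psi(s)\le\big(\theta s-(1-\theta)\big)\lambda+O(m)\ \text{ for } s_0<s<\tau.\tag{3}$$

Let R ⊂ V be cut out by j general large conditions. Since θτ > γ, Lemma 2(b) gives dim R = dim V − jμ.

**Step 2: uniformity in K₀.** We claim that dim(R ∩ V(K₀)) ≤ ψ(s) for all K₀ simultaneously.

Let 𝒯 be the variety of frames. The pairs (K₀, t) with t ∈ 𝒯^j that violate the bound form a closed set. Suppose it dominates 𝒯^j. Each Grassmannian of K has dimension at most τ². So, for some K₀, the fibre has an irreducible component Z of codimension at most τ² in 𝒯^j.

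Project Z to the first 1, 2, …, j factors in turn. The dimension of the image increases by dim 𝒯 at all but at most τ² steps. Hence Z dominates the product of some j − τ² factors. This contradicts the definition of ψ(s).

**Step 3: small conditions.** Impose general small conditions on R, with drops ε_i ≤ κτ. If ε_{j′} = κτ, the remaining dimension is dim V − jμ − j′κτ and we are done.

Otherwise there is an i with j′ ≤ i < j′ + κτ and ε_{i+1} = ε_{i+2} = ε < κτ. Lemma 1 gives a subspace W with R_i ⊂ W ⊂ R, of rank ε, such that

$$\dim W\ge j'\varepsilon=\varepsilon\theta\lambda/\kappa+O(m).\tag{4}$$

It suffices to prove that W = 0. Then R_i = 0, so the dimension after j′ small conditions is at most (κτ)².

Let W^⊥ be the annihilator of W in K ⊗ Λ. For a general frame, W^⊥ ∩ (K⊗Q) has dimension κτ − ε > 0. Fix such a frame. Let K₀ be the smallest subspace for which K₀ ⊗ Q contains this intersection. Its codimension s satisfies s < τ and κs ≤ ε.

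Let Λ₀ ⊂ Λ be spanned by the products having a vector of the fixed frame as a factor. Then dim Λ₀ = O(m). We claim that

$$K_0\otimes\Lambda\ \subset\ W^\perp+K\otimes\Lambda_0.\tag{5}$$

Let Q_α be the basis of Q given by the generators of the Q_{ij}. Since the intersection has locally constant dimension, each of its elements extends to a holomorphic family Σ k_α(t) ⊗ Q_α(t) ∈ W^⊥ over nearby frames t.

Each Q_α contains a product of two frame vectors that occurs in no other basis element. Move these two vectors in arbitrary directions h and h′, and take the mixed second derivative. The result lies in W^⊥.

Any term in which a basis element of Q is differentiated at most once lies in K ⊗ Λ₀. The only other term is k_α ⊗ hh′. The vectors k_α obtained in this way span K₀, and the products hh′ span Λ. This proves (5).

By (5), a subspace of W of codimension O(m) vanishes on K₀ ⊗ Λ. After O(m) further linear equations, needed only in case (G), it lies in V(K₀). Step 2 gives dim W ≤ ψ(s) + O(m).

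If ε ≥ 1, then (4) gives dim W ≥ max(1/κ, s)·θλ + O(m). This contradicts (3). Hence ε = 0. Since the spaces Q span Λ, the space W vanishes on K ⊗ Λ.

In case (S) this means W = 0. In case (G), any ω ∈ W vanishes on ⋀²H′ ∧ H. For h ∈ H′, the value ω(e₁,e₂,h) therefore depends only on the class of e₁e₂ in ⋀²(H/H′). It vanishes for the j frames of the large conditions. Their classes span, because j ≥ τ³ for large m. So ω descends to ⋀³(H/H′). There the j equations ω(e₁,e₂,e₃) = 0 force ω = 0. ∎

### 5.2 Proof of Proposition 9

Fix τ ≥ τ₀.

**Case (G).** Regard N, M, q₀ and Δ as functions of m. Put j′ = q₀(m−τ) and j = q₀(m) − j′. Then j′ = m²/54 + O(m) and j = τm/27 + O(1), so Lemma 10 applies.

Specialize j′ of the frames into H′. For these, F = F′ ⊕ (K⊗Q), where F′ is the corresponding space for H′. Since M(m) = M(m−τ) + 9τ, we have

$$\dim V-j\mu-9\tau j'=(N-q_0M)(m)-(N-q_0M)(m-\tau)<9m .$$

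Consider the forms that satisfy all the conditions, and restrict them to ⋀³H′. The image has dimension at most Δ(m−τ), and Lemma 10 bounds the kernel. By semicontinuity,

$$\Delta(m)\le\Delta(m-\tau)+9m$$

for large m. Hence lim sup Δ/m² ≤ 9/(2τ).

**Case (S).** Write H₁ = ⊕K_l with τ ≤ τ_l = dim K_l < 2τ. Write q₀ = Σ j_l with |j_l − q₀τ_l/a| ≤ 1. For j_l of the frames, specialize e₁, f₁, g₁ into K_l.

Each F then splits into a large condition in its own slice and a small condition in every other slice. Slice l receives j_l general large conditions, with μ = M − 3(a−τ_l), and q₀ − j_l general small conditions.

Since 3q₀ = θλ + O(m), Lemma 10 applies. Moreover,

$$\tau_l\,bc-j_l\mu-3\tau_l(q_0-j_l)\ \le\ \frac{\tau_l}{a}(N-q_0M)+M\ \le\ 2M .$$

Summing over the slices gives Δ ≤ 2Ma/τ ≤ 18η²m²/τ for large m.

In both cases τ can be taken arbitrarily large, so Δ = o(m²). ∎

## 6. Proof of Theorem B

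**Grassmannians.** The case k = 3 is Theorem 8. For k ≥ 4 we use Theorem A and Lemma 6. Inequality (1) reads

$$2\binom mk\ge(3k(m-k)+4)^3 .$$

For fixed k ≥ 4 it holds for all large m. It holds at (k,m) = (16,32), because $\binom{32}{16}=601080390>772^3$.

Let k ≥ 16. Passing from (k,2k) to (k+1,2k+2) multiplies the left side by at least 3 and the right side by at most (17/16)⁶. Now put l = m − k ≥ k. Passing from m to m+1 multiplies the left side by 1 + k/(l+1), and the right side by at most (1+1/l)³, which is smaller. So (1) holds whenever k ≥ 16.

**Segre–Veronese varieties.** Since N ≤ (n+1)^δ, inequality (1) forces δ ≥ 4. It also excludes the Segre variety (ℙ¹)⁴. Lemma 5 and Theorem A give part 3 and the first assertion of part 2.

**Bounded aspect ratio.** The case d = 3 is Theorem 8. For d ≥ 4 put a = min a_i. Then (1) follows from 2a^{d−3} ≥ (3dη)³, which fails for only finitely many pairs (a,d).

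**Equal factors.** For a = 2, nondefectivity for all d ≥ 5 is the theorem of [CGG]. For a ≥ 3 and d ≥ 11 we need 2a^d ≥ (3d(a−1)+4)³. At (a,d) = (3,11) this reads 354294 ≥ 343000. The ratio of the two sides increases with both a and d in this range.

**Chow varieties.** Suppose there are m+1 variables. The case m = 1 is trivial. Nondefectivity is proved in [Ab] for m = 2, and in [TV] for m = 3 and for d = 3.

For m, d ≥ 4 we have n = md and $N=\binom{m+d}{d}$. Put u = min(m,d) and v = max(m,d). Then N ≥ v⁴/4!, and N ≥ v⁷/7! if u ≥ 7. The right side of (1) is O(u³v³). So (1) and the hypotheses of Lemma 7 hold with finitely many exceptions, and Theorem A applies. ∎
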